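# The Gersten conjecture in ramified mixed characteristic: semistable schemes and large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gersten conjecture, locally for the Nisnevich topology, for strictly semistable schemes of any dimension over a discrete valuation ring of mixed characteristic $(0,p)$. It holds for étale cohomology with invertible coefficients and for $K$-theory with arbitrary finite coefficients. We also show that Bloch's complex $\mathbb Z(n)$ is locally acyclic above degree $n$, which identifies it étale-locally, modulo $p^r$, with Sato's $p$-adic Tate twist. By a second method we prove the Bloch–Ogus theorem for every excellent regular local ring, for invertible coefficients whose prime factors exceed the dimension. An example shows that with $p$-power coefficients the Zariski-local statement can fail at a node.

## 1. Introduction

Let $R$ be a regular local ring with fraction field $F$, and let $m$ be invertible in $R$. The Gersten conjecture for étale cohomology asserts the exactness of

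$$0\to H^q(R,\mu_m^{\otimes n})\to H^q(F,\mu_m^{\otimes n})\to\bigoplus_{\operatorname{ht}x=1}H^{q-1}(k(x),\mu_m^{\otimes n-1})\to\cdots.\tag{1}$$

There is an analogous conjecture for $K_*(R;\mathbb Z/m)$.

### Previous results

- Both conjectures hold if $R$ contains a field (Quillen [Q], Bloch–Ogus [BO], Panin [P]).
- Both hold if $R$ is essentially smooth over a discrete valuation ring (Gillet–Levine [GiL], with [Gi, GeL]; Geisser [Ge]; Lüders [Lü]).
- Sakagaito [Sa1] proved (1) for excellent henselian rings of dimension two. In [Sa2] he proved variants for normal crossing varieties, and for $p$-adic Tate twists on two-dimensional semistable families.
- Lüders [Lü] proposed a programme for the semistable case. He carried it out for $t_1t_2=\pi$ under an additional effaceability hypothesis.
- For general regular local rings there are partial results. For example, the Chow groups vanish for complete rings of dimension at most four [Lee], and the $K_2$-complex is exact at its first two terms [Li].
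- In general the $K$-theoretic conjecture is false at the residue characteristic. Feld [F] gave a counterexample with $\mathbb Z/3$-coefficients for the cusp $3+x^2-y^3=0$. An integral counterexample appears in [O].

### Results

Let $V$ be a discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, fraction field $K$ and arbitrary residue field $\kappa$. For $a\in\mathbb N^d\smallsetminus\{0\}$ put

$$T_a=\operatorname{Spec}V[t_1,\dots,t_d]/(t_1^{a_1}\cdots t_d^{a_d}-\pi).$$

This scheme is regular.

**Definition.** A ring $R$ is *monomial* if $R=\mathcal O^h_{X,x}$, where $X$ is of finite type over $V$, the point $x$ lies in the special fibre, and one of the following holds.

1. $X$ is smooth over some $T_a$.
2. $X$ is regular and $\pi=ut_1^{a_1}\cdots t_e^{a_e}$ on $X$, with $u$ a unit, all $a_i\ge1$ and $p\nmid a_1$. Moreover the $t_i$ are part of a regular system of parameters at $x$, and $V(t_1,\dots,t_e)$ is smooth over $\kappa$.

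This includes the henselian local rings along the special fibre of any strictly semistable scheme. It also allows non-reduced special fibres.

**Theorem A.** Let $R$ be monomial.

1. The complex (1) is exact for all $q,n$ and all $m$ prime to $p$.
2. The Gersten conjecture holds for $K_*(R;\mathbb Z/m)$ for every $m\geq1$.
3. The integral higher Chow groups $H^i(R,\mathbb Z(n))=CH^n(R,2n-i)$ vanish for $i>n$.

Section 3 deduces Bloch's formula, Sato's conjecture on $p$-adic Tate twists, and new cases of the Claborn–Fossum conjecture.

**Theorem B.** Let $R$ be any excellent regular local ring, of dimension $d$. If $m$ is invertible in $R$ and every prime factor of $m$ exceeds $d$, then (1) is exact for all $q,n$. The Gersten conjecture also holds for $K_*(R;\mathbb Z/\ell)$ for every invertible prime $\ell>d$.

Theorem B needs no henselization and no hypothesis on $R/p$. In Theorem A(2), on the other hand, henselization cannot simply be omitted.

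**Theorem C.** Let $p$ be odd. Let $R$ be the Zariski local ring at the node of the regular Weierstrass model of the Tate curve $\mathbb G_m/p^{\mathbb Z}$ over $\mathbb Q_p$. Then $R^h$ is monomial, but
$$K_{2p-2}(R;\mathbb Z/p^2)\to K_{2p-2}(\operatorname{Frac}R;\mathbb Z/p^2)$$
is not injective.

Theorem A rests on the following statement. It says that the non-local ring $R[1/\pi]$ satisfies Voevodsky's injectivity theorem for local rings.

**Theorem D.** Let $R$ be monomial, and let $\mathcal F$ be a homotopy invariant presheaf with transfers on smooth $K$-schemes. Then $\mathcal F(R[1/\pi])\to\mathcal F(\operatorname{Frac}R)$ is injective.

The proof uses no presentation lemma. We pull a class back along a family of monomial substitutions. Nodal curves show that the result is an affine function of each exponent parameter. A generically trivial class vanishes for suitable exponents, and extrapolation shows that it vanishes for the identity substitution.

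I do not prove (1) at primes $\ell\le d$ for general regular local rings, nor Zariski-locally at those primes for semistable schemes.

## 2. Proof of Theorem D

Extend $\mathcal F$, by colimits, to limits of smooth affine $K$-schemes along étale maps. Finite correspondences and homotopies between such schemes descend to a finite stage.

Let $Y$ be a $V$-scheme whose generic fibre is of this kind. Call $\alpha\in\mathcal F(Y_K)$ *null at* $y\in Y$ if it vanishes on $Y'_K$ for some étale neighbourhood $(Y',y')\to(Y,y)$ with $k(y')=k(y)$. Equivalently, $\alpha$ vanishes on $\mathcal O^h_{Y,y}[1/\pi]$.

Nullity is preserved by pullback. If $\alpha$ is null at $y$, then it is null on a dense open subset of $\overline{\{y\}}$, because $Y'\to Y$ has a section over such a subset.

### 2.1. Two lemmas

The first lemma is in the spirit of the relative curve arguments of Suslin and Voevodsky, but the closed fibre may be singular or non-reduced. The stabilization of $H^1$ in its proof is a classical argument of Zariski.

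**Lemma 2.1.** Let $U$ be the spectrum of a noetherian henselian local domain dominating $V$, with $U_K$ a limit as above. Let $C$ be an integral affine $U$-scheme of finite type. Assume that $C_K\to U_K$ is a smooth curve and that the closed fibre $C_0$ has pure dimension one.

Let $c\in C_0$ be a closed point, and let $\Xi$ be the set of generic points of the components of $C_0$ through $c$. Suppose that $\alpha\in\mathcal F(C_K)$ is null at each point of $\Xi$, and that $\rho$ is a rational function invertible at each point of $\Xi$. Let $\operatorname{div}_c\rho$ be the part of the divisor of $\rho$ on $C_K$ formed by the prime divisors whose closures contain $c$.

Then $\operatorname{div}_c\rho$ is a finite correspondence from $U_K$ to $C_K$, and $(\operatorname{div}_c\rho)^*\alpha=0$.

*Proof.* Shrink $C$ around $c$ so that all components of $C_0$ pass through $c$ and $\alpha$ is null at every point of $C_0\smallsetminus\{c\}$. The function $\rho$ is a quotient of regular functions invertible on $\Xi$. We may therefore assume that $\rho$ is regular and vanishes at $c$.

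The point $c$ is isolated in the closed fibre of $V(\rho)$. Since $U$ is henselian, $V(\rho)$ has an open and closed part $D$ which is finite over $U$ and local with closed point $c$. Then $D_K$ is finite flat over $U_K$, with cycle $\operatorname{div}_c\rho$.

Let $\bar C$ be an integral projective closure of $C$ over $U$, and let $\mathcal I$ be the ideal of $\bar C\smallsetminus C$. The scheme $D$ is an effective Cartier divisor on $\bar C$ disjoint from this boundary. So there are exact sequences
$$0\to\mathcal I((n-1)D)\to\mathcal I(nD)\to\mathcal O_D(nD)\to0.$$
As $D$ is affine, the maps $H^1(\mathcal I((n-1)D))\to H^1(\mathcal I(nD))$ are surjective. These modules are noetherian, so the maps are bijective for large $n$. Hence for every large $n$ there is a section $s$ of $\mathcal I(nD)$ which generates $\mathcal O(nD)$ along $D$.

The function $1/s$ is a morphism $f:\bar C\to\mathbb P^1_U$ with $f^{-1}(0)=nD$, and it sends the boundary to $\infty$. Thus $f^{-1}(\mathbb A^1_U)\subset C$ is proper and quasi-affine over $\mathbb A^1_U$, hence finite. Over $K$ it is flat, being fibrewise a finite map of smooth curves. With $D'=f^{-1}(1)$, homotopy invariance gives
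$$n\,[D_K]^*\alpha=[D'_K]^*\alpha.$$

The scheme $D'$ is a disjoint union of henselian local schemes whose closed points lie in $C_0\smallsetminus\{c\}$. Each of them lifts to an étale neighbourhood on which $\alpha$ vanishes. So the right side is zero. Using two consecutive values of $n$ gives the result. ∎

**Lemma 2.2.** Let $R$ be a noetherian local ring with maximal ideal $\mathfrak m=(t_1,\dots,t_e)$. Every $h\in R$ is a finite sum $\sum_{\nu\in S}u_\nu t^\nu$ with $S\subset\mathbb N^e$ and $u_\nu\in R^\times$.

*Proof.* Degree by degree, choose elements $c_\nu$, each zero or a unit, with $h\equiv\sum_{|\nu|<N}c_\nu t^\nu \pmod{\mathfrak m^N}$ for all $N$. Let $S$ be the set of minimal exponents with $c_\nu\neq0$. It is finite by Dickson's lemma.

Put $J=(t^\nu:\nu\in S)$. Then $h-\sum_{\nu\in S} c_\nu t^\nu$ lies in $\bigcap_N(\mathfrak mJ+\mathfrak m^N)=\mathfrak mJ$. Absorb this remainder into the coefficients. ∎

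### 2.2. Reductions

In case (2) of the definition, the functions $t_0=uz^{a_1},\ t_1/z,\ t_2,\dots,t_e$ define a map $X\times\mathbb G_m\to T_{(1,a)}$. It is smooth at $(x,1)$. Indeed, $t_1,\dots,t_e$ is a regular sequence on both sides, and modulo this sequence the map is $uz^{a_1}:V(t_1,\dots,t_e)\times\mathbb G_m\to\mathbb A^1_\kappa$, which is smooth.

The ring $R$ is a retract of the henselization at $(x,1)$. So the theorem for that ring implies the theorem for $R$. Finally, a smooth $T_a$-scheme is locally étale over some $T_{(a,0,\dots,0)}$.

We may thus assume that $X$ is étale over $T=T_a$. We argue by induction on $\dim\mathcal O_{X,x}$. Let $\alpha$ lie in the kernel. After replacing $X$ by a connected affine Nisnevich neighbourhood of $x$, we have $\alpha\in\mathcal F(X_K)$ and
$$\alpha|_{X_K[1/h]}=0\quad\text{for some }0\ne h\in\mathcal O(X).$$
By induction, $\alpha$ is null at every proper generization of $x$ in the special fibre. Let $\bar x$ be the image of $x$ in $T$.

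Let $A$ be a regular local ring which is finite over $R$, étale over $R[1/\pi]$, and has residue field $k(x)$. Put $U=\operatorname{Spec}A$. Call a $V$-morphism $U\to T$ *centred* if its restriction to the closed point is the given map $\operatorname{Spec}k(x)\to T$.

A centred morphism $\phi$ lifts uniquely to a morphism $U\to X$ which extends the inclusion of $x$. The lift comes from a local homomorphism $R\to A$. Write $\alpha(\phi)\in\mathcal F(U_K)$ for the pullback of $\alpha$ along it.

**Lemma 2.3.** Let $N$ be a normal integral affine $U$-scheme of finite type, with $N_K=\mathbb G_m\times U_K$ and with closed fibre $N_0$ of pure dimension one. Let $\gamma:N\to T$ be a $V$-morphism sending no generic point of $N_0$ to $\bar x$. Let $\rho$ be a rational function invertible at these generic points.

Suppose that the divisor of $\rho$ on $N_K$ is $\sum n_i\sigma_{i,K}$, where the $\sigma_i:U\to N$ are sections with $\gamma\sigma_i$ centred. Then $\sum n_i\,\alpha(\gamma\sigma_i)=0$.

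*Proof.* The scheme $C=N\times_TX$ is étale over $N$. The lift of $\gamma\sigma_i$ defines a section $\tilde\sigma_i$ of $C$. Let $c$ be the closed point of one of these sections.

A generic point of $C_0$ specializing to $c$ maps to a proper generization of $x$ in the special fibre. So the pullback of $\alpha$ is null there.

The preimage of $\sigma_i$ in $C$ is étale over the henselian scheme $U$. It contains $c$ exactly when $\tilde\sigma_i$ passes through $c$, and then its component through $c$ is $\tilde\sigma_i$. Hence $\operatorname{div}_c\rho=\sum_{c\in\tilde\sigma_i}n_i\tilde\sigma_{i,K}$. Apply Lemma 2.1 to the connected component of $C$ containing $c$, and sum over the points $c$. ∎

Renumber so that $1,\dots,e$ are the indices $i$ with $a_i>0$ and $t_i(x)=0$. We have $e\geq1$.

### 2.3. Points that are not generic in their stratum

Suppose that the elements $t_j(x)$, $j>e$, are algebraically dependent over $\kappa$. Choose $j>e$ such that $t_j(x)$ is algebraic over the field generated by the others.

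Take $A=R$ and $N=\mathbb G_{m,U}$, with coordinate $z$. Define $\gamma$ by modifying the given map $U\to T$ as follows.

- If $a_j=0$, replace $t_j$ by $t_j+z-1$.
- If $a_j>0$, replace $(t_j,t_1)$ by $(z^{a_1}t_j,\,z^{-a_j}t_1)$. In this case $t_j(x)\neq0$.

The image of the generic point of $N_0$ has larger transcendence degree over $\kappa$ than $\bar x$, so it is not $\bar x$. Lemma 2.3 with $\rho=z-1$ shows that $\alpha$ is null at $x$.

### 2.4. The second-difference relation

From now on the $t_j(x)$, $j>e$, are algebraically independent. Then $\bar x$ is the generic point of $V(t_1,\dots,t_e)$, and $t_1,\dots,t_e$ is a regular system of parameters of $R$. If $e=1$, then $R[1/\pi]$ is a field and there is nothing to prove. Assume $e\ge2$.

For an integer $n\geq 1$ put
$$A=R[s_1,\dots,s_e]/(s_i^n-t_i).$$
This is a ring of the type considered in §2.2, and it is free of rank $n^e$ over $R$.

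Call a tuple $\tau=(\tau_1,\dots,\tau_e)$ *admissible* if each $\tau_i$ is a non-constant monomial in $s_1,\dots,s_e$ with non-negative exponents, and $\prod_{i\le e}\tau_i^{a_i}=\prod_{i\le e}t_i^{a_i}$. Sending $t_i$ to $\tau_i$ for $i\le e$, and keeping the other coordinates, defines a centred morphism. Write $\alpha(\tau)$ for the corresponding class.

For $i<e$ and a Laurent monomial $\lambda$, let $\tau^{i,\lambda}$ be obtained from $\tau$ by replacing $(\tau_i,\tau_e)$ with $(\tau_i\lambda^{a_e},\tau_e\lambda^{-a_i})$.

**Lemma 2.4.** If $\tau$, $\tau^{i,\lambda}$ and $\tau^{i,1/\lambda}$ are admissible, then
$$\alpha(\tau^{i,\lambda})-2\alpha(\tau)+\alpha(\tau^{i,1/\lambda})=0.$$

*Proof.* Put $y=\tau_iz^{a_e}$ and $y'=\tau_ez^{-a_i}$. Let $N$ be the spectrum of the integral closure of $A[y,y']$ in $A[1/\pi][z^{\pm1}]$. By excellence it is finite over $A[y,y']$, and $N_K=\mathbb G_m\times U_K$. Define $\gamma:N\to T$ by substituting $(y,y')$ for $(\tau_i,\tau_e)$ in the morphism given by $\tau$.

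The product $y^{a_i}y'^{a_e}$ lies in the maximal ideal of $A$. So $N_0$ is finite over the plane curve $yy'=0$. By semicontinuity of fibre dimension it has no isolated points. Hence it has pure dimension one, and at each of its generic points $\xi$ one of $y,y'$ is a unit. In particular $\gamma(\xi)\ne\bar x$.

For $\omega\in\{\lambda,1,\lambda^{-1}\}$, the substitution $z=\omega$ maps $A[y,y']$ into $A$. Since $A$ is normal, it defines a section of $N$. These three sections give the three tuples in the statement. Take
$$\rho=\frac{(1-\lambda/z)(1-\lambda^{-1}/z)}{(1-1/z)^2}=\frac{(1-z/\lambda)(1-z\lambda)}{(1-z)^2}.$$

If $y$ is a unit at $\xi$, then $(\omega/z)^{a_e}=\tau_i\omega^{a_e}/y$ lies in the maximal ideal of $\mathcal O_{N,\xi}$, by admissibility. By normality so does $\omega/z$. The first expression then shows that $\rho$ is a unit at $\xi$.

If $y'$ is a unit at $\xi$, use $(z/\omega)^{a_i}=\tau_e\omega^{-a_i}/y'$ and the second expression. Now apply Lemma 2.3. ∎

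### 2.5. Extrapolation

Put $b=a_e$ and $\varpi=s_1\cdots s_e$. For $k,w\in\mathbb Z^{e-1}$ define $\tau(k,w)$ by
$$\tau_i=s_i^{\,n-bk_i}\varpi^{\,bw_i}\quad(i<e),\qquad\tau_e=s_e^n\prod_{i<e}\bigl(s_i^{k_i}\varpi^{-w_i}\bigr)^{a_i}.$$
When this tuple is admissible, put $f(k,w)=\alpha(\tau(k,w))$.

By Lemma 2.4, with $\lambda=s_i^{-1}$ or $\lambda=\varpi$, the second difference of $f$ in each variable vanishes on any box of admissible parameters. Consequently:

> $(*)$ If $f$ vanishes on a sub-box containing two consecutive values of each varying parameter, then it vanishes on the whole box.

Write $h=\sum_{\nu\in S}u_\nu t^\nu$ in $R$, as in Lemma 2.2. Let $B\ge1$ bound all entries of all $\nu\in S$. Choose integers $W_1,\dots,W_{e-1}$ successively with
$$W_i>B\sum_{l<i}(W_l+3).$$
These choices do not depend on $n$. Put $q=\lceil n/b\rceil-1$, so that $1\le n-bq\le b$. Assume that $n$ is so large that
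$$q-1-\sum_{i<e}a_i(W_i+1)>Bb\sum_{l<e}(W_l+3).$$

Let $k\in\{q-1,q\}^{e-1}$ and $0\le w_i\le W_i+1$. For $i<e$, every exponent of $\tau_i$ lies in $[bw_i,\,b(w_i+2)]$, and the exponent of $s_i$ is positive. Every exponent of $\tau_e$ is at least the left side of the last inequality. So $\tau(k,w)$ is admissible.

Suppose moreover that $w_i\in\{W_i,W_i+1\}$ for all $i$. Then
$$\operatorname{ord}_{s_j}\tau_i>B\sum_{l<i}\operatorname{ord}_{s_j}\tau_l\qquad(1\le i,j\le e).$$
Order $S$ lexicographically, comparing the last coordinate first, and let $\nu_0$ be its least element. For every other $\nu\in S$, these inequalities show that all exponents of $\tau^\nu/\tau^{\nu_0}$ are positive.

Therefore $h$ pulls back to $\tau^{\nu_0}$ times a unit of $A$, and so to a unit of $A[1/\pi]$. The map $U_K\to X_K$ thus factors through $X_K[1/h]$, and $f(k,w)=0$.

Applying $(*)$ in $w$ gives $f(k,0)=0$ for $k\in\{q-1,q\}^{e-1}$. The tuples $\tau(k,0)$ are admissible for all $k\in[0,q]^{e-1}$. Applying $(*)$ in $k$ gives $f(0,0)=0$.

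But $\tau(0,0)=(t_1,\dots,t_e)$. So $\alpha$ vanishes on the finite étale cover $A[1/\pi]$ of $R[1/\pi]$. By transfer, $n^e\alpha=0$ in $\mathcal F(R[1/\pi])$. This holds for all large $n$, so $\alpha=0$. Theorem D is proved. ∎

## 3. Proof of Theorem A

In both cases of the definition, $\pi$ is a unit times $t_1^{a_1}\cdots t_e^{a_e}$ in $R$, where all $a_i\ge1$ and the $t_i$ are part of a regular system of parameters. For disjoint $J,L\subset\{1,\dots,e\}$ put
$$Y(J,L)=\operatorname{Spec}\bigl(R/(t_j:j\in J)\bigr)[t_l^{-1}:l\in L].$$

If $J\neq\emptyset$, then $Y(J,\emptyset)$ is a henselization of a smooth $\kappa$-scheme. If $j\notin J\cup L$, then $Y(J\cup j,L)$ is the regular divisor $t_j=0$ in $Y(J,L)$, with complement $Y(J,L\cup j)$.

### 3.1. Parts (1) and (2)

Let $H$ denote either of the two theories, summed over all degrees and twists. For regular $Y$, the Gersten complex is the $E_1$-page of the coniveau spectral sequence, by absolute purity [Fu] or by dévissage [Q]. Let $A^c(Y)$ be its cohomology in codimension $c$.

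Call $Y$ *acyclic* if $A^c(Y)=0$ for all $c>0$. In that case the spectral sequence collapses and $H(Y)=A^0(Y)$. So we must show that $\operatorname{Spec}R$ is acyclic. Both $H$ and $A^*$ have localization sequences, and $\partial(\{t_j\}\cdot y)=\pm y|_{t_j=0}$.

**Step 1: $\operatorname{Spec}R[1/\pi]$ is acyclic.** On smooth $K$-schemes, $A^c$ is the cohomology of the sheafification of $H$. This sheaf is homotopy invariant and has transfers. For $K$-theory, the transfers exist because homotopy sheaves of orientable motivic spectra have them [D].

Hence $A^c$ is a homotopy invariant presheaf with transfers [MVW, Lecture 13]. For $c>0$ it vanishes on fields, so Theorem D applies.

**Step 2: $Y(J,L)$ is acyclic if $J\ne\emptyset$.** For $L=\emptyset$ this is [Q, BO]. The general case follows by induction on $|L|$ from the exact sequence
$$A^c(Y(J,L))\to A^c(Y(J,L\cup j))\to A^c(Y(J\cup j,L)).$$

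**Step 3: $H(Y(\emptyset,L))\to H(Y(J,L))$ is surjective if $J\neq\emptyset$.** First let $L=\emptyset$. For coefficients prime to $p$, both sides agree with the value on the residue field, by rigidity (see [Ga] for $K$-theory). For a regular local $\mathbb F_p$-algebra, $K_*(-;\mathbb Z/p^r)$ is generated by symbols of units [GeL, Ke], and units lift to $R$.

Now use induction on $|L|$. Let $y\in H(Y(J,L\cup j))$. Its boundary lifts to some $z\in H(Y(\emptyset,L))$. Then $y\mp\{t_j\}z$ has boundary zero, so it comes from $H(Y(J,L))$. It therefore lifts, and so does $y$.

**Step 4: $Y(\emptyset,L)$ is acyclic for every $L$.** Use descending induction on $|L|$, starting from Step 1. For $j\notin L$ and $c>0$ there is an exact sequence
$$A^{c-1}(Y(\emptyset,L\cup j))\xrightarrow{\ \partial\ }A^{c-1}(Y(j,L))\to A^c(Y(\emptyset,L))\to0.$$
For $c\geq2$ the middle group is zero by Step 2. For $c=1$ it equals $H(Y(j,L))$, and $\partial$ is surjective by Step 3 and multiplication by $\{t_j\}$.

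The case $L=\emptyset$ proves (1) and (2). ∎

### 3.2. Part (3)

Higher Chow groups have localization sequences over $V$ [Le].

For functions $u_1,\dots,u_n$ on $Y$, consider the subscheme of $Y\times\Delta^n$ defined by $x_i=-u_ix_0$ for $1\le i\le n$. If the $u_i$ are units, it misses all proper faces. It then defines a class $[u_1,\dots,u_n]\in H^n(Y,\mathbb Z(n))$. Over a field this is the Milnor symbol, up to sign [NS].

If $u_1=t_j$ and the other $u_i$ are units, the subscheme meets only the face $x_1=0$. Computing this intersection gives
$$\partial[t_j,u_2,\dots,u_n]=\pm[u_2,\dots,u_n]|_{t_j=0}.\tag{2}$$

We claim that for $J\ne\emptyset$ the group $H^i(Y(J,L),\mathbb Z(n))$ vanishes when $i>n$, and is generated by symbols of units of $Y(\emptyset,L)$ when $i=n$. For $L=\emptyset$ this follows from the Gersten resolution over a field [Bl] and from [Ke]. Localization and (2) give the induction on $|L|$, exactly as in Steps 2 and 3.

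Theorem D, applied to $H^i(-,\mathbb Z(n))$, gives $H^i(R[1/\pi],\mathbb Z(n))=0$ for $i>n$. By descending induction on $|L|$, for $i>n$ the group $H^i(Y(\emptyset,L),\mathbb Z(n))$ is the cokernel of
$$\partial:H^{i-1}(Y(\emptyset,L\cup j),\mathbb Z(n))\to H^{i-2}(Y(j,L),\mathbb Z(n-1)).$$
The target is zero if $i>n+1$. If $i=n+1$, the map is surjective by the claim and (2). ∎

### 3.3. Consequences

**Corollary 3.1 (Bloch's formula).** Let $X$ be strictly semistable over $V$. For every $m\ge1$,
$$CH^n(X)/m\cong H^n_{\rm Nis}(X,\mathcal K_n(\mathbb Z/m)).$$
If $p\nmid m$, this group is also $H^n_{\rm Nis}(X,\mathcal H^n(\mu_m^{\otimes n}))$.

*Proof.* By Theorem A and the field case, the sheafified Gersten complexes are resolutions. Their terms are sums of direct images from spectra of fields, so they are acyclic for the Nisnevich topology. ∎

This is the input required in [Lü, Remark 1.4] to restrict cycles of any codimension to the special fibre.

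**Corollary 3.2 (Sato's conjecture [St, Conjecture 1.4.1(1)]).** Let $\kappa$ be perfect, let $X$ be semistable over $V$, and let $0\le n\le\dim X$. Then $\mathbb Z/p^r(n)_{\text{ét}}\cong\mathfrak T_r(n)_X$.

*Proof.* It is known that $\tau_{\le n}\mathbb Z/p^r(n)_{\text{ét}}\cong\mathfrak T_r(n)_X$ ([Z, §4]; see also [Sa2, §1]). The strict henselizations along the special fibre are filtered colimits of monomial rings along étale maps. By Theorem A(3), the truncation is unnecessary. ∎

**Corollary 3.3 (Claborn–Fossum).** If $R$ is monomial, then $CH^c(\widehat R)=0$ for $c>0$. For complete $V$ this includes every ring $V[[t_1,\dots,t_d]]/(t^a-\pi)$.

*Proof.* By Popescu's theorem, $\widehat R$ is a filtered colimit of monomial rings $R_\lambda$. On regular $\mathbb Q$-schemes we have $CH^c=H^c_{\rm Zar}(-,\mathcal K_c)$ [P]. Hence
$$CH^c(\widehat R[1/\pi])=\varinjlim CH^c(R_\lambda[1/\pi])=0.$$
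For $c\geq 2$, the groups $CH^{c-1}(\widehat R/t_i)$ vanish by [P], and localization concludes the proof. For $c=1$, use that $\widehat R$ is factorial. ∎

## 4. Proof of Theorem B

We may assume that $R$ has mixed characteristic $(0,p)$ and that $d\ge2$, since the other cases are known. Let $\ell>d$ be a prime different from $p$. In particular $\ell$ is odd.

The use of Adams weights on the coniveau spectral sequence goes back to Soulé [So2]. The passage to a smooth ring through a henselian pair is a device of Hoobler, also used in [Lü]. We apply both to $K$-theory modulo $\ell$ and modulo the Bott element.

### 4.1. Coefficients modulo $\ell$

Put $O=\mathbb Z_{(p)}[\zeta_\ell]$, and let $\beta\in K_2(O;\mathbb Z/\ell)$ be the Bott element. For an excellent regular $O$-scheme $Y$, let $C^n(Y)$ be Kato's complex. Its term in degree $a$ is
$$\bigoplus_{x\in Y^{(a)}}K^M_{n-a}(k(x))/\ell.$$
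We use four known facts.

**(a)** By the norm residue theorem [V] and [JSS], $C^n(Y)$ is, up to signs, the Gersten complex of $H^n(-,\mu_\ell^{\otimes n})$.

**(b)** For a field $F$ over $O$, we have $K_*(F;\mathbb Z/\ell)=(K^M_*(F)/\ell)[\beta]$ [W, §VI.4]. The map from Milnor to Quillen $K$-theory respects residues and norms. So the Gersten complex of $K_*(Y;\mathbb Z/\ell)$ is $\bigoplus_{n,j}\beta^jC^n(Y)$.

**(c)** The Gersten conjecture for $K_*(-;\mathbb Z/\ell)$ holds for semilocalizations of smooth $\mathbb Z_{(p)}$-algebras [GiL, Gi].

**(d)** If $(A,I)$ is a henselian pair with $\ell\in A^\times$, then $K_*(A;\mathbb Z/\ell)\cong K_*(A/I;\mathbb Z/\ell)$ [Ga].

**Proposition 4.1.** Let $R'$ be a finite étale $R$-algebra which is also an $O$-algebra. Then $H^a(C^n(R'))=0$ for all $a>0$ and all $n$.

*Proof.* **Step 1: the theory $E$.** Let $g$ be a primitive root modulo $\ell$. The motivic Snaith theorem [GS] presents the $K$-theory spectrum $KGL$ as the localization of $\Sigma^\infty_+B\mathbb G_m$ at the periodicity class. Hence the $g$-th power map of $\mathbb G_m$ induces a ring endomorphism $\psi$ of $KGL[1/g]$ over $O$. This is the Adams operation.

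The operation $\psi$ multiplies the following classes by $g$:

- the class of a unit in $K_1$;
- the element $\beta$, which comes from $\pi_2(B\mathbb G_m(O);\mathbb Z/\ell)$;
- the class $1-[\mathcal O(-1)]\in K_0(\mathbb P^1)$, which generates $K_0(\mathbb A^1\text{ on }0)$.

Let $E$ be the cofibre of $\beta:\Sigma^2KGL/\ell\to KGL/\ell$. Since $\psi\circ\beta\simeq\beta\circ(g\psi)$, we can choose an endomorphism of $E$ compatible with $\psi$. We denote it by $\psi$ as well. It acts on $E$-cohomology with supports of all regular $O$-schemes, and therefore on their coniveau spectral sequences.

By (b), $\pi_jE(F)=K_j^M(F)/\ell$ for a field $F$. By dévissage, the coniveau spectral sequence thus takes the form
$$E_2^{a,n}=H^a(C^n(Y))\ \Longrightarrow\ \pi_{n-a}E(Y),\qquad d_r:E_r^{a,n}\to E_r^{a+r,\,n+r-1}.\tag{3}$$

**Step 2: $\psi$ acts on $E_1^{a,n}$ by $g^n$.** Let $x$ have codimension $a$. The summand at $x$ is generated by the images of the integral classes
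$$\theta\cdot\{u_1,\dots,u_{n-a}\}\in K_{n-a}(\mathcal O_{Y,x}\text{ on }x).$$
Here the $u_i$ are units and $\theta$ is the Koszul class of a regular system of parameters. The class $\theta$ is a product of $a$ pullbacks of the generator of $K_0(\mathbb A^1\text{ on }0)$. So $\psi$ multiplies each of the $n$ factors by $g$.

**Step 3: $\psi$ acts on $\pi_jE(R')$ by $g^j$.** Choose a surjection onto $R'$ from a polynomial $O$-algebra, possibly in infinitely many variables. Let $A$ be the henselization along its kernel. Then $A$ is semilocal, and it is a filtered colimit of semilocalizations $A_\lambda$ of smooth $O$-algebras. By (d),
$$\pi_jE(R')=\varinjlim\pi_jE(A_\lambda).$$
By (b) and (c), the spectral sequence (3) for $A_\lambda$ is concentrated in $a=0$. So $\pi_jE(A_\lambda)=E_2^{0,j}$, and Step 2 applies.

**Step 4: conclusion.** Consider (3) for $R'$. Every closed point of $\operatorname{Spec}R'$ lies on a regular closed curve which avoids the other closed points. Tame symbols are surjective, so $E_2^{d,n}=0$. Thus only the columns $0\le a\le d-1\le\ell-2$ occur.

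A differential $d_r$ with $r\ge2$ between these columns has $0<r-1<\ell-1$. It maps the eigenvalue $g^n$ to the different eigenvalue $g^{n+r-1}$, so it is zero.

Hence $E_2^{a,n}$ is a subquotient of $\pi_{n-a}E(R')$. By Steps 2 and 3 it is killed by $g^n-g^{n-a}$. For $0<a\leq\ell-2$ this is a unit modulo $\ell$. ∎

Adjoining $\zeta_\ell$ is a finite étale extension of degree $\ell-1$. By transfer, (a) and (b), the Gersten conjecture therefore holds for $K_*(-;\mathbb Z/\ell)$ and for every $\mu_\ell^{\otimes n}$, over every finite étale $R$-algebra.

### 4.2. Coefficients modulo $\ell^r$

Gersten exactness does not pass formally to extensions of coefficients, so a further argument is needed.

Let $\Gamma=(\mathbb Z/\ell^r)^\times$, which is cyclic. The cyclotomic $\Gamma$-torsor over $R$ turns each finite $\mathbb Z/\ell^r[\Gamma]$-module $M$ into an étale sheaf. Write $D^i_a(-)$ for the cohomology of $\operatorname{Spec}R$ with supports in codimension at least $a$. Purity gives exact sequences
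$$D^{n+a}_{a+1}(M(n))\to D^{n+a}_a(M(n))\to\bigoplus_{\operatorname{ht}x=a}H^{n-a}(k(x),M(n-a))\xrightarrow{\partial}D^{n+a+1}_{a+1}(M(n)).$$

For $a\ge1$ consider the statement

> $S_a(M)$: the map $D^{n+a}_a(M(n))\to D^{n+a}_{a-1}(M(n))$ is zero for all $n$.

All twists $\mu_{\ell^r}^{\otimes j}$ occur among the modules $M$. So the statements $S_a(M)$, for all $a$ and $M$, imply the exactness of (1) by the usual splicing. Conversely, §4.1 gives $S_a(P/\ell)$ for every permutation $\mathbb Z[\Gamma]$-lattice $P$.

Call an exact sequence $0\to M'\to M\to M''\to0$ *good* if $H^q(F,M(q))\to H^q(F,M''(q))$ is surjective for all $q$ and all fields $F$ over $R$.

**Lemma 4.2.** For a good sequence:

1. $S_a(M')$ and $S_a(M'')$ imply $S_a(M)$.
2. $S_{a+1}(M')$ and $S_a(M)$ imply $S_a(M'')$.

*Proof.* (1) Let $y\in D_a^{n+a}(M(n))$. By $S_a(M'')$, its image with coefficients in $M''$ is the boundary of a class on the points of height $a-1$. By goodness, lift that class to a class $z$ with coefficients in $M$. Then $y-\partial z$ comes from $D^{n+a}_a(M'(n))$. So it dies in $D_{a-1}^{n+a}$, and hence so does $y$.

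(2) Let $y\in D^{n+a}_a(M''(n))$, with connecting class $\delta y\in D_a^{n+a+1}(M'(n))$. By goodness, $\delta y$ vanishes at the points of height $a$. So it comes from $D^{n+a+1}_{a+1}(M'(n))$, and it is zero by $S_{a+1}(M')$. Thus $y$ lifts to coefficients in $M$, and $S_a(M)$ applies. ∎

For a permutation lattice $P$, the sequences $0\to P/\ell^{s-1}\to P/\ell^s\to P/\ell\to0$ are good, by Shapiro's lemma and the norm residue theorem. So Lemma 4.2(1) gives $S_a(P/\ell^r)$ for all $a$.

For arbitrary $M$, choose a permutation lattice $P$ and a map $P\to M$ which is surjective on the invariants of every subgroup. Its kernel $P'$ satisfies $H^1(\Delta,P')=0$ for all subgroups $\Delta\subset\Gamma$. Since $\Gamma$ is cyclic, the Endo–Miyata theorem [EM] shows that $P'$ is a direct summand of a permutation lattice.

The higher Hilbert 90 theorem [V] states that $H^{q+1}_{\text{ét}}(F,\mathbb Z_{(\ell)}(q))=0$. Applied to finite extensions of $F$, it gives $H^{q+1}_{\text{ét}}(F,P'\otimes\mathbb Z_{(\ell)}(q))=0$. Hence
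$$H^q_{\text{ét}}(F,P\otimes\mathbb Z_{(\ell)}(q))\to H^q(F,M(q))$$
is surjective. This map factors through the cohomology of $(P/\ell^r)(q)$. So the sequence $0\to M'\to P/\ell^r\to M\to0$ is good.

The statement $S_a$ is trivial for $a>d$. Lemma 4.2(2) now proves $S_a(M)$ for all $M$, by descending induction on $a$. This completes the proof of Theorem B. ∎

## 5. Proof of Theorem C

Let $\mathcal E$ be the Tate curve and $F$ its function field. The closed points of $\operatorname{Spec}R[1/p]$ are the points of $\mathcal E$ which reduce to the node. Every other closed point of $\mathcal E$ has a unit as a Tate parameter. The node is split, so $R^h$ is monomial.

Let $L\subset\mathbb Q_p(\zeta_{p^2})$ be the subfield of degree $p$. It is totally ramified. Let $G=\langle\gamma\rangle$ be its Galois group.

The Galois action on $M=\mu_{p^2}^{\otimes(p-1)}$ factors faithfully through $G$. So $\gamma$ acts by an integer $u$ with $v_p(u-1)=1$. A generator $\theta$ of $M$ gives an exact sequence
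$$0\to\mathbb Z_{(p)}[G]\xrightarrow{\gamma-u}\mathbb Z_{(p)}[G]\to M\to0.$$
This has two consequences. First, $D\mapsto\operatorname{cor}(\theta D)$ induces an isomorphism
$$\bigl(\operatorname{Div}(\mathcal E_L)\otimes\mathbb Z_{(p)}\bigr)/(\gamma-u)\cong\bigoplus_{Q\in\mathcal E^{(1)}}H^0(k(Q),M).\tag{4}$$
Second, by Hilbert 90, every class in $H^1(F,M(1))$ has the form $\operatorname{cor}(\theta\cup f)$ with $f\in(FL)^\times$. Its residues correspond to $\operatorname{div}f$ under (4).

Consider the composite
$$\nu:\operatorname{Div}(\mathcal E_L)\xrightarrow{\rm sum}\mathcal E(L)=L^\times/p^{\mathbb Z}\xrightarrow{v_L}\mathbb Z/p.$$
It is $G$-invariant, so it factors through (4). It kills principal divisors, and it kills every point whose parameter is a unit.

Let $P\in\mathcal E(L)$ have a uniformizer of $L$ as its parameter. Then $P$ reduces to the node and $\nu(P)=1$. Hence no class in $H^1(F,M(1))$ has residue $\theta$ at $P$ and residue zero at all other closed points of $\operatorname{Spec}R[1/p]$.

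We pass to $K$-theory with Soulé's Chern classes [So1]:
$$c:K_{2p-1}(-;\mathbb Z/p^2)\to H^1(-,M(1)),\qquad c':K_{2p-2}(-;\mathbb Z/p^2)\to H^0(-,M).$$
Over a completion $k(Q)((s))$, every class $z$ is the sum of an unramified class and $\pm\{s\}\partial z$. The product formula therefore gives $\partial c(z)=\pm(p-1)c'(\partial z)$.

The product formula also shows that $c'$ sends the $(p-1)$-st power of the Bott element of $L(\zeta_p)$ to $\pm(p-2)!$ times a generator of $M$. Since $[L(\zeta_p):L]$ is prime to $p$, there is a class $y\in K_{2p-2}(L;\mathbb Z/p^2)$ with $c'(y)=\theta$.

Place $y$ at the height-one point $P$ of $\operatorname{Spec}R$. It is a cocycle in the Gersten complex, because $K_{2p-3}(\mathbb F_p;\mathbb Z/p^2)=0$. By the above it is not a coboundary.

In dimension two, the codimension-one column of the coniveau spectral sequence survives from $E_2$ to $E_\infty$. So $y$ yields a nonzero, generically trivial element of $K_{2p-2}(R;\mathbb Z/p^2)$. ∎
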